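\documentclass[titlepage,11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand\blackslug{\hbox{\hskip 1pt \vrule width 4pt height 8pt depth 1.5pt
        \hskip 1pt}}
\newcommand\bbox{\hfill \quad \blackslug \bigbreak}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}\par\medskip}
\newcommand{\own}{\operatorname{own}}
\newcommand{\lst}{\operatorname{list}}
\newtheorem{thm}{}[section]

\title{Excluding a forest bounds the chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove the Gy\'arf\'as--Sumner conjecture: for each forest $H$ and integer $k$, the graphs with no induced copy of $H$ and with clique number at most $k$ have bounded chromatic number. The main new tool is a covering theorem for hypergraphs in which the hyperedges through any one element are almost covered by a few hyperedges. We also show that the natural rooted strengthening of the conjecture is false, already for a tree with seven vertices.
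\end{abstract}

\section{Introduction}

Gy\'arf\'as~\cite{gyarfas} and Sumner~\cite{sumner} independently proposed the following.
\begin{thm}\label{conj}
{\bf Conjecture: }If $H$ is a forest, then the chromatic number of an $H$-free graph is bounded in terms of its clique number.
\end{thm}
(Here {\em $H$-free} means having no induced copy of $H$. We write $\chi$ for chromatic number, $\omega$ for clique number, and $N(v)$ for the set of neighbours of $v$.) The statement fails for every $H$ with a cycle, because of graphs with large girth and large chromatic number.

The cases previously known include paths~\cite{gyarfasprob}, trees of radius two~\cite{gst,kp}, subdivided stars~\cite{scott}, and some further trees with a restricted pattern of branching~\cite{distant,kz,brooms}; see~\cite{survey}. For a few forests the bound is known to be polynomial. Scott, Seymour and Spirkl~\cite{starforest} proved this for star-forests, and Nguyen~\cite{p5} for the five-vertex path.

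For a general tree $H$, the published results weaken the conclusion. In a graph with bounded clique number and very large chromatic number, Scott~\cite{scott} found an induced subdivision of $H$, and Nguyen, Scott and Seymour~\cite{note} found a copy of $H$ in which all paths from the root are induced. In another direction, $H$-free graphs with $n$ vertices and bounded clique number have chromatic number $n^{o(1)}$~\cite{nearlinear}, and Bierbaumer and Buci\'c~\cite{bb} recently lowered this to $(\log n)^{O(1)}$. We prove \ref{conj} in full:

\begin{thm}\label{main}
For every forest $H$ and integer $k\ge 1$ there exists $c$ such that $\chi(G)\le c$ for every $H$-free graph $G$ with $\omega(G)\le k$.
\end{thm}

The proof gives no useful estimate for $c$, and so it does not answer the question of~\cite{starforest}, which forests admit a polynomial bound. It does give polynomial bounds when combined with other work. For instance, Chudnovsky, Cook, Davies and Oum~\cite{pollyanna} showed that in any hereditary class where $\chi$ is bounded by a function of $\omega$, the bull-free graphs satisfy a polynomial bound. (The {\em bull} is a triangle with two disjoint pendant edges.) Hence:

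\begin{thm}
For every forest $H$ there is a polynomial $f$ such that $\chi(G)\le f(\omega(G))$ whenever $G$ is $H$-free and bull-free.
\end{thm}

One might hope to prove \ref{main} by finding an induced subgraph in which every vertex is the root of a copy of $H$. In the last section we show that this cannot be done:

\begin{thm}\label{rooted}
There are triangle-free graphs with arbitrarily large chromatic number in which every non-null induced subgraph has a vertex that is not the centre of an induced one-subdivision of $K_{1,3}$.
\end{thm}

Here is the plan of the proof of \ref{main}. In section~2 we find the greatest height at which trees occur robustly in a counterexample. In sections~3 and~4 we use the failure at the next height to construct boundedly many partitions into stable sets, each class lying in a neighbourhood, such that every neighbourhood is essentially covered by a few classes. In sections~5 and~6 we use these partitions to build a tree.

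The classes play a role like that of the ``templates'' of Gy\'arf\'as, Szemer\'edi and Tuza~\cite{gst} and Kierstead and Penrice~\cite{kp}, and colouring an auxiliary digraph of bounded outdegree on them is in the spirit of those papers. Controlling only one kind of unwanted edge at a time is suggested by~\cite{note}, though the trees of section~6 have the opposite defect to theirs. Beyond Ramsey theory and the Sauer--Shelah lemma, the only external ingredient is the $(p,q)$-theorem of Matou\v{s}ek~\cite{matousek}.

\section{Independent trees}

Every forest is an induced subgraph of a complete $d$-ary tree of height $h$, for some $d,h\ge 2$. So suppose that \ref{main} fails for such a tree, with $k$ as small as possible. Let $G$ be the disjoint union of a sequence of finite graphs that exclude this tree, have clique number at most $k$, and have chromatic number tending to infinity. Thus $G$ excludes the tree, its components are finite, and by the minimality of $k$ its neighbourhoods have bounded chromatic number. We fix $G$ until the end of section~6.

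A set $X\subseteq V(G)$ is {\em large} if $\chi(G[X])$ is infinite, and {\em small} otherwise. A finite union of small sets is small. When we call the sizes of a family of sets {\em bounded}, we mean that one finite number bounds them all; it may depend on earlier choices. We often use that a loopless digraph of bounded outdegree has finite chromatic number.

The following is standard (compare~\cite{lozin}).
\begin{thm}\label{vc}
There is an integer $D\ge 2$ such that for every finite $A\subseteq V(G)$, the pair $(N(w)\cap A,\{w\}\cap A)$ takes at most $(|A|+1)^D$ values as $w$ ranges over $V(G)$.
\end{thm}
\Proof
By the Sauer--Shelah lemma, it is enough to bound the size of a set $A$ all of whose subsets have the form $N(w)\cap A$. Let the excluded tree have $t$ vertices, and choose $q$ such that any $q$ vertices of $G$ include a stable set of size $t$. If $A$ is big enough, it has a stable subset that we can identify with $\{0,1\}^q\times\{1,\ldots,t\}$. For $1\le i\le q$, choose $w_i$ adjacent to just those members of this subset whose $i$th coordinate is 1. Some $t$ of the $w_i$ form a stable set, and each pattern of adjacency to them is realized by $t$ vertices of our subset. So $G$ has an induced copy of every bipartite graph with $t$ vertices, a contradiction.~\bbox

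We keep this value of $D$ throughout. Here is the theorem of Matou\v{s}ek~\cite{matousek}, in the form we need.

\begin{thm}\label{pq}
Let there be given a set of ``objects'', a set of ``probes'', and a relation ``catches'', such that each object is caught by some probe. Suppose that the probes catch only $O(n^D)$ different subsets of any $n$ objects. Then for every $m$ there exists $c$ such that, for every finite set $\mathcal F$ of objects, either
\begin{itemize}
\item there are $m$ members of $\mathcal F$ of which each probe catches at most $D$; or
\item there are at most $c$ probes that together catch every member of $\mathcal F$.
\end{itemize}
\end{thm}
In each application there will be one or two kinds of probe. For each kind, either the probes are vertices, and catching is determined by adjacency and equality to boundedly many vertices of the object; or each object is caught by boundedly many probes of that kind. So the counting hypothesis will always hold, by \ref{vc}.

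An {\em $r$-tree} is an induced copy in $G$ of the rooted complete $d$-ary tree of height $r$. Thus there is no $h$-tree. The {\em body} of a rooted tree is the set of its vertices other than the root. A vertex {\em hits} a rooted tree if it belongs to the tree or has a neighbour in its body. It {\em touches} the tree if it hits it or is adjacent to its root. A set hits or touches a tree if one of its members does. For $\Pi\subseteq V(G)$, a set of $r$-trees in $\Pi$ is {\em $\Pi$-independent} if each vertex of $\Pi$ hits at most $D$ of them. In particular, at most $D$ of them share a root.

\begin{thm}\label{grow}
For all $r,c$ there exists $c'$ with the following property. Let $v\in \Pi$ and $W\subseteq \Pi$ with $|W|\le c$. Let $L$ be a $\Pi$-independent set of at least $c'$ $r$-trees, whose roots are adjacent to $v$ and have no neighbours in $W$. Then $v$ and some $d$ members of $L$ form an $(r+1)$-tree, with root $v$, that is not hit by $W$.
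\end{thm}
\Proof
Discard the at most $D(c+1)$ trees hit by $W\cup\{v\}$. The vertices of one tree hit only boundedly many others, so many of the remaining trees do not hit one another. By Ramsey's theorem, $d$ of these have pairwise nonadjacent roots. Since $v\notin W$, the result follows.~\bbox

A large set $U$ is {\em $r$-rich} if for every large $X\subseteq U$ and every $m$, there is a $U$-independent set of $m$ $r$-trees in $X$ whose roots have a common neighbour in $X$. Every large set is $0$-rich, since a set inducing a graph of bounded degree is small. By \ref{grow}, no set is $r$-rich with $r\ge h-1$. Choose $j$ maximum such that some set is $j$-rich, and fix a $j$-rich set $U$.

For $X\subseteq U$, a finite set $L\subseteq X$ is {\em free in $X$} if there is a $U$-independent set of $j$-trees in $X$ with one rooted at each vertex of $L$. Subsets of free sets are free, and a set free in $X$ is free in every superset of $X$ within $U$.

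\begin{thm}\label{guards}
Let $X\subseteq U$ be large. Then:
\begin{itemize}
\item there are arbitrarily big sets, free in $X$, that have a common neighbour in $X$; and
\item there is a large $Y\subseteq X$, and for each $w\in Y$ a set $g(w)\subseteq X$ of bounded size, such that $g(w)$ hits every $(j+1)$-tree in $Y$ whose root is adjacent to $w$.
\end{itemize}
\end{thm}
\Proof
The first statement holds because $U$ is $j$-rich. Since $X$ is not $(j+1)$-rich, there exist a large $Y\subseteq X$ and a number $m$ such that no $X$-independent set of $m$ $(j+1)$-trees in $Y$ has roots with a common neighbour in $Y$. Now apply \ref{pq}, with the vertices of $X$ as probes, each catching the trees it hits.~\bbox

\section{A covering theorem}

This section does not involve $G$.

\begin{thm}\label{cover}
For all integers $K,D\ge 1$ there exists $M$ with the following property. Let $\mathcal H$ be a set of subsets of a set $V$, called hyperedges. Let $\mathcal I$ be a set of finite subsets of $V$, called independent, that is closed under taking subsets. Suppose that for each $a\in V$ there are hyperedges $W_1(a),\ldots,W_K(a)$ such that
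\begin{quote}
$(*)$ if $a\in H\in\mathcal H$ and $L\subseteq H$ is independent, then at most $K$ elements of $L$ lie outside $W_1(a)\cup\cdots\cup W_K(a)$.
\end{quote}
Then there exists $\mathcal C\subseteq \mathcal H$, with each element of $V$ in boundedly many members of $\mathcal C$, such that every independent $M$-set included in a hyperedge has more than $D$ elements in some member of $\mathcal C$.
\end{thm}
\Proof
The first claim is immediate from $(*)$.

\step{1}{If $x\ge 1$, and a hyperedge contains $a$ and at least $2Kx$ elements of an independent set $L$, then some $W_i(a)$ contains at least $x$ elements of $L$.}

Independent sets $\Omega,\Omega'$ are {\em $\delta$-apart} if no hyperedge contains both at least $\delta|\Omega|$ elements of $\Omega$ and at least $\delta|\Omega'|$ elements of $\Omega'$.

\step{2}{Let $a\in V$. In a family of pairwise $\delta$-apart independent sets, each of size at least $1/\delta$, at most $K$ members $\Omega$ have $2K\delta|\Omega|$ or more elements in a hyperedge containing $a$.}

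By (1), each such $\Omega$ has at least $\delta|\Omega|$ elements in some $W_i(a)$, and no two can use the same $i$. So (2) holds.

\medskip

An {\em $M$-family} is a set of independent $M$-sets, each included in a hyperedge. It is {\em coverable} if there exists $\mathcal C\subseteq\mathcal H$, with each element in boundedly many members, such that every set in the family has more than $D$ elements in a member of $\mathcal C$. A finite union of coverable $M$-families is coverable. We must find $M$ such that every $M$-family is coverable.

\step{3}{Let $p>D$ and $0<\delta\le 1$, and let $M\ge (2K)^3p/\delta$. If $\mathcal O$ is an $M$-family that is not coverable, then for every $n$, some hyperedge contains at least $p$ elements of each of $n$ pairwise $\delta$-apart members of $\mathcal O$.}

Put $t=2Kp$ and $\theta=2Kt$. Two sets are {\em linked} if some hyperedge contains at least $\theta$ elements of each. Well-order $\mathcal O$ and examine its members in turn, accepting some of them and choosing some hyperedges. We accept $L$ if it has fewer than $t$ elements in each hyperedge chosen so far. We then choose one hyperedge including $L$. We also choose every hyperedge $W_i(a)$ that contains at least $t$ elements of $L$, where $a$ belongs to an earlier accepted set linked to $L$. At the end, each member of $\mathcal O$ has at least $t>D$ elements in a chosen hyperedge.

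A hyperedge $H$ contains $\theta$ or more elements of at most $K+1$ accepted sets. To see this, let $L'$ be the first such set, and take $a\in H\cap L'$. Each later such set $L$ is linked to $L'$, and by (1) has at least $t$ elements in some $W_i(a)$. That hyperedge is chosen when $L$ is accepted, so the same $i$ cannot serve again.

Since $\delta M\ge 2K\theta$, it follows from this and (1) that each accepted set fails to be $\delta$-apart from at most $MK(K+1)$ accepted sets, itself included. Put $N=nMK(K+1)$. If some hyperedge contains at least $p$ elements of each of $N$ accepted sets, then $n$ of these are pairwise $\delta$-apart, as required. So suppose that there is no such hyperedge.

By (1), each accepted set $L$ is then linked to at most $MKN$ accepted sets, so boundedly many hyperedges are chosen when $L$ is accepted. Each of them contains at least $t$ elements of $L$. If one of them contains an element $e$, then by (1) some $W_i(e)$ contains at least $p$ elements of $L$; and for a given $e$, this happens for at most $KN$ sets $L$. Thus each element is in boundedly many chosen hyperedges, and $\mathcal O$ is coverable, a contradiction. So (3) holds.

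\medskip

We use (3) to construct a configuration forbidden by (2). For $0\le \ell\le K+1$ put $\delta_\ell=(2K)^{\ell-K-2}$, and let $p_0=\max(D+1,1/\delta_0)$. An {\em $(\ell,p)$-claw} over $\mathcal O$ is a sequence $(R;\Omega_0,\ldots,\Omega_\ell)$ such that:
\begin{itemize}
\item each {\em window} $\Omega_i$ is a subset of a member of $\mathcal O$, and has at least $p$ elements;
\item the {\em root} $R$ is a $p$-subset of $\Omega_0$; and
\item $\Omega_1,\ldots,\Omega_\ell$ are pairwise $\delta_\ell$-apart, and for $1\le i\le \ell$ some hyperedge includes $R\cup\Omega_i$.
\end{itemize}
An {\em $(\ell,p,n)$-system} over $\mathcal O$ consists of $n$ $(\ell,p)$-claws, called {\em left}, and $n$ $(0,p)$-claws, called {\em right}, such that:
\begin{itemize}
\item windows with the same index in different claws on the same side are $\delta_\ell$-apart; and
\item for each left root $R$ and right root $S$, some hyperedge includes $R\cup S$.
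\end{itemize}
The system has {\em colour $\kappa$} if $R\subseteq W_\kappa(b)$ for every left root $R$ and every element $b$ of a right root.

Let $A(\ell)$ be the following statement: for each $p\ge p_0$ there exists $M\ge p$, depending only on $p,\ell,K,D$, such that over every non-coverable $M$-family there are $(\ell,p,n)$-systems for all $n$. By (3), applied with $2n$ in place of $n$, $A(0)$ is true.

\step{4}{If $A(\ell)$ holds, then it holds with the extra requirement that each system has a colour.}

Take an $(\ell,p',n')$-system, where $p'=pK2^{2Kp}$ and $n'$ is sufficiently large. List $2Kp$ elements of each left root, and list all elements of each right root. Given a left list, a right list, and an entry $b$ of the latter, (1) provides $\kappa$ such that $W_\kappa(b)$ contains $p$ entries of the left list. Record $\kappa$ and the positions of these entries. By the bipartite Ramsey theorem, we can keep $n$ claws on each side so that the record depends only on the position of $b$. Some $p$ positions of $b$ have the same record. Shrink the right roots to these positions, and the left roots to the recorded positions. So (4) holds.

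\step{5}{For $0\le \ell\le K$, $A(\ell)$ implies $A(\ell+1)$.}

Given $p$, put $M_{K+1}=p$. For $s=K+1,\ldots,1$, let $M_{s-1}$ be the value of $M$ that (4) gives for the root size $M_s$. Let $M=M_0$, let $\mathcal O_0$ be a non-coverable $M$-family, and let $n\ge 1$. Put $n^*=n+K(\ell+1)(\ell+2)nM$.

For $s=1,\ldots,K+1$ we find a colour $\kappa_s$ and a non-coverable $M_s$-family $\mathcal O_s$, each of whose members is a right root of an $(\ell,M_s,n^*)$-system of colour $\kappa_s$ over $\mathcal O_{s-1}$. Suppose that $\mathcal O_{s-1}$ has been found, but for every colour the family of such roots is coverable. Let $\mathcal C$ witness that their union is coverable. The members of $\mathcal O_{s-1}$ with at most $D$ elements in each member of $\mathcal C$ form a non-coverable family. By (4) there is an $(\ell,M_s,n^*)$-system over this family that has a colour, and its right roots contradict the choice of $\mathcal C$. Hence $\mathcal O_s$ exists.

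Choose $s<s'$ with $\kappa_s=\kappa_{s'}=\kappa$, and an $(\ell,M_{s'},n^*)$-system of colour $\kappa$ over $\mathcal O_{s'-1}$. Let $(S_i;\Theta_i)$ for $1\le i\le n$ be $n$ of its right claws, and choose $b_i\in S_i$. Let $(Q_i;\Phi_i)$ for $1\le i\le n$ be the roots and first windows of $n$ of its left claws.

Each $\Theta_i$ is a subset of some $B_i\in\mathcal O_s$, and $B_i$ is a right root of an $(\ell,M_s,n^*)$-system of colour $\kappa$. For $i=1,\ldots,n$ in turn, we choose a left claw $(R_i;\Omega_{i0},\ldots,\Omega_{i\ell})$ from that system, whose windows are $\delta_{\ell+1}$-apart from $\Theta_i$ and from all windows of the claws already chosen. The sets to be avoided have at most $(\ell+2)nM$ elements in all. By (2), each of these elements rules out at most $K(\ell+1)$ claws, so the choice is possible.

Take $(R_i;\Omega_{i0},\ldots,\Omega_{i\ell},\Theta_i)$ for $1\le i\le n$ as new left claws; this is permissible because $R_i\cup B_i$ lies in a hyperedge. Take the $(Q_i;\Phi_i)$ as new right claws. The required pairs of windows are all $\delta_{\ell+1}$-apart. Since $b_i$ belongs to both $B_i$ and $S_i$, and both systems have colour $\kappa$, we have $R_i\cup Q_{i'}\subseteq W_\kappa(b_i)$ for all $i,i'$. After shrinking all roots to size $p$ we obtain an $(\ell+1,p,n)$-system over $\mathcal O_0$. So (5) holds.

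\medskip

Therefore $A(K+1)$ is true; let $M$ be the value it gives for $p=p_0$. Over a non-coverable $M$-family there would be a $(K+1,p_0)$-claw. Its windows $\Omega_1,\ldots,\Omega_{K+1}$ are pairwise $(1/2K)$-apart, and each lies in a hyperedge with any given element of the root, contrary to (2). So every $M$-family is coverable, which completes the proof of \ref{cover}.~\bbox

\section{Covering the neighbourhoods}

A {\em scheme} on a large set $X\subseteq U$ consists of:
\begin{itemize}
\item partitions $P_1,\ldots,P_K$ of $X$ into stable sets, called {\em classes} (classes of different partitions are regarded as different);
\item for each class $C$, a vertex $w_C$ adjacent to all of $C$; and
\item for each $v\in X$, a set $\lst(v)$ of boundedly many classes, such that each subset of $N(v)$ that is free in $X$ has only boundedly many vertices outside these classes.
\end{itemize}
The scheme is {\em within $X'$} if $X'$ includes $X$ and all the vertices $w_C$. A scheme restricts to a scheme on each large subset of $X$.

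\begin{thm}\label{scheme}
There is a scheme within every large set $X'\subseteq U$.
\end{thm}
\Proof
By \ref{guards}, there are large sets $X'=U_j\supseteq U_{j+1}\supseteq\cdots\supseteq U_h=X$ with the following property. For $j<r\le h$, each $w\in U_r$ has a set $g_r(w)\subseteq U_{r-1}$ of bounded size that hits every $(j+1)$-tree in $U_r$ whose root is adjacent to $w$. All trees in this proof are in $X$.

For $j\le r\le h$, an {\em $r$-labelling} consists of a set of {\em labels}; a set $W(\lambda)\subseteq U_r$ for each label $\lambda$; and for each $v\in X$, a set $Z(v)\subseteq X$ and two sets of labels $\own(v)$ and $J(v)$. We require that $W(\lambda),Z(v),\own(v),J(v)$ have bounded size, and that
\begin{quote}
for each $v\in X$ and each $r$-tree $\tau$ whose root $u$ is adjacent to $v$, either $Z(v)$ hits $\tau$, or $W(\lambda)$ touches $\tau$ for some $\lambda\in J(v)\cap\own(u)$.
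\end{quote}
There is an $h$-labelling with all these sets empty, because there are no $h$-trees.

\step{1}{If $j<r\le h$ and there is an $r$-labelling, then there is an $(r-1)$-labelling.}

Let $W^+(\lambda)\subseteq U_{r-1}$ be the union of $W(\lambda)$ and the sets $g_r(w)$ with $w\in W(\lambda)$. We define two types of sets of $(r-1)$-trees.
\begin{itemize}
\item For each label $\lambda$, $S_\lambda$ consists of the trees that are touched by $W^+(\lambda)$ and whose root $a$ satisfies $\lambda\in J(a)$.
\item For each $v\in X$ and $\Gamma\subseteq\own(v)$, $E(v,\Gamma)$ consists of the trees that are touched by no $W^+(\lambda)$ with $\lambda\in\Gamma$, and whose root $a$ is adjacent to $v$ and satisfies $J(a)\cap\own(v)=\Gamma$.
\end{itemize}
These sets are finite. Let $\mathcal H(v)$ consist of the sets $S_\lambda$ with $\lambda\in\own(v)$ and the sets $E(v,\Gamma)$. It has bounded size, and its members cover all $(r-1)$-trees with root adjacent to $v$.

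We apply \ref{cover}. The ground set is the disjoint union of $X$ and the set of $(r-1)$-trees. The hyperedges are the empty set and the sets just defined, each enlarged by adding the roots of its trees. The independent sets are the $X$-independent sets of trees. To a vertex $a$, and to every tree with root $a$, we assign the boundedly many hyperedges
$$\mathcal W(a)=\{S_\lambda:\lambda\in J(a)\}\cup\bigcup_{z\in Z(a)}\mathcal H(z).$$
We must check $(*)$, for some constant $K$. So let $H$ be a hyperedge containing a tree with root $a$. If $H=S_\lambda$, then $H\in\mathcal W(a)$. Otherwise $H=E(v,\Gamma)$, where $v$ is adjacent to $a$ and $\Gamma=J(a)\cap\own(v)$.

Let $L\subseteq H$ be independent and disjoint from every member of $\mathcal W(a)$. No root of a tree in $L$ has a neighbour in $Z(a)$. If $L$ is big enough, then by \ref{grow}, $v$ and $d$ members of $L$ form an $r$-tree $\tau$ that is not hit by $Z(a)$. By the definition of an $r$-labelling, some $w\in W(\lambda)$ touches $\tau$, where $\lambda\in\Gamma$. But $W^+(\lambda)$ touches no member of $L$, and so it does not hit $\tau$. Hence $w$ is adjacent to $v$. Since $r\ge j+1$, the top $j+2$ levels of $\tau$ form a $(j+1)$-tree, which $g_r(w)$ must hit. This is impossible, because $g_r(w)\subseteq W^+(\lambda)$. So $L$ has bounded size, and $(*)$ holds.

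Let $M$ and $\mathcal C$ be given by \ref{cover}. Apply \ref{pq} to the $(r-1)$-trees, with two kinds of probe. A vertex of $X$ catches the trees it hits, and a member of $\mathcal C$ catches the trees it contains. No hyperedge contains $M$ trees of which each probe catches at most $D$. So the trees in any one hyperedge are caught by boundedly many probes.

The new labels are the members of $\mathcal C$. The new $\own(u)$ is the set of those that contain the vertex $u$. The new $Z(v)$ and $J(v)$ are the two kinds of probe that together catch the trees in the members of $\mathcal H(v)$. Finally, for $C\in\mathcal C$ put $W(C)=W^+(\lambda)$ if $C=S_\lambda$, and $W(C)=\{v\}$ if $C=E(v,\Gamma)$. (If $C$ is empty, put $W(C)=\emptyset$; if $C$ has several descriptions, use any one.) Then $W(C)$ touches every tree in $C$, so we have an $(r-1)$-labelling. So (1) holds.

\medskip

Thus there is a $j$-labelling. For each label $\lambda$ and each $w\in W(\lambda)$, call $\{u\in X\cap N(w):\lambda\in\own(u)\}$ a {\em cell} of $\lambda$. Each vertex is in boundedly many cells.

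Let $v\in X$, and let $L\subseteq N(v)$ be free in $X$. Of the $j$-trees that witness this, only boundedly many are hit by $Z(v)$ or by some $W(\lambda)$ with $\lambda\in J(v)$. Each of the others is touched but not hit by $W(\lambda)$, for some $\lambda\in J(v)$ that belongs to $\own(u)$, where $u$ is its root. Hence $u$ is in a cell of $\lambda$. So all but boundedly many vertices of $L$ are in cells of labels in $J(v)$.

Each cell lies in the neighbourhood of a vertex of $X'$, so we can split it into boundedly many stable cells. Pass to a large subset of $X$ whose vertices all belong to the same number $K$ of cells, and order the cells through each vertex. Let $P_i$ group the vertices according to their $i$th cell. Each cell meets the subset in a union of at most $K$ classes, and so we obtain a scheme. This completes the proof of \ref{scheme}.~\bbox

A scheme within $X'$ is {\em minimal} if it has as few partitions as possible among the schemes within $X'$. Given a scheme on $X$ and a set $Y\subseteq X$, a subset of a class of $P_i$ is {\em generic in $Y$} if it is free in $Y$ and has at most $D$ vertices in each class of every other partition.

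\begin{thm}\label{generic}
A minimal scheme on $X$ has at least one partition. For each partition $P_i$, each large $Y\subseteq X$ and each $m$, some class of $P_i$ has an $m$-subset that is generic in $Y$.
\end{thm}
\Proof
The first assertion follows from \ref{guards}. Suppose that the second fails for $P_i,Y,m$. Apply \ref{pq} to the $j$-trees in $Y$. The probes are the vertices of $U$, each catching the trees it hits, and the classes of the other partitions, each catching the trees whose roots it contains.

No $mD$ trees rooted in one class $C\in P_i$ can have each probe catching at most $D$ of them, for their roots would include a generic $m$-set. So boundedly many probes catch all the trees rooted in $C$. Replace $C$, in every list, by the classes among these probes. The vertices among the probes hit only boundedly many members of any $U$-independent set. Thus we obtain a scheme on $Y$ without $P_i$, contrary to minimality.~\bbox

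\section{Classes cannot be dominated}

\begin{thm}\label{undominated}
Let $P$ be one of the partitions of a minimal scheme on $X$, and let $C(x)$ denote the class of $P$ containing $x$. Then every large $X_0\subseteq X$ has a large subset $Y$ with the following property. For every choice of sets $W(C)\subseteq Y\;(C\in P)$ of bounded size, the set of all $x\in Y$ with a neighbour in $W(C(x))$ is small.
\end{thm}
\Proof
Suppose not. By \ref{guards}, choose a large $Y_1\subseteq X_0$, and sets $g(w)\subseteq X_0$ of bounded size for $w\in Y_1$, such that $g(w)$ hits every $(j+1)$-tree in $Y_1$ with root adjacent to $w$. Let $m$ be a sufficiently large integer. A vertex $u\in Y_1$ {\em marks} $C\in P$ if $N(u)\cap C$ includes an $m$-set that is generic in $Y_1$.

\step{1}{There exists $c$ such that for each $w\in Y_1$, the neighbours of $w$ in $Y_1$ mark at most $c$ classes altogether.}

Let $u\in N(w)\cap Y_1$ mark $C$, by means of a generic set $L$. By \ref{grow}, with $\Pi=U$, all but boundedly many vertices of $L$ have a neighbour in $g(w)$. Hence all but boundedly many lie in classes from the lists $\lst(w')$ with $w'\in g(w)$. Since $m$ is sufficiently large, one of these classes contains more than $D$ vertices of $L$. As $L$ is generic, that class is $C$. So (1) holds.

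\step{2}{There are large sets $Y_1\supseteq Y_2\supseteq\cdots$ and maps $y_n:Y_{n+1}\to Y_n$ such that, for each $x\in Y_{n+1}$, the vertex $y_n(x)$ is adjacent to $x$ and marks $C(x)$, and $C(y_n(x))$ is disjoint from $Y_{n+1}$.}

Suppose that $Y_n$ has been found. By our assumption there are sets $W(C)\subseteq Y_n$, all of size at most some $b$, and a large set of vertices $x\in Y_n$ each with a neighbour $y_n(x)\in W(C(x))$. Let $B$ be the set of those $x$ for which $y_n(x)$ does not mark $C(x)$. No class of $P$ has a $bm$-subset that is generic in $B$, since $m$ of its vertices would have the same image under $y_n$. So $B$ is small by \ref{generic}, and we discard it.

The digraph on $P$ with edges from $C(x)$ to $C(y_n(x))$ has bounded outdegree, and has no loops because classes are stable. Colour it properly with finitely many colours. Let $Y_{n+1}$ be a large set of the remaining vertices whose classes all have the same colour. So (2) holds.

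\medskip

Choose $d'$ such that any $d'$ vertices of $G$ include a stable set of size $d$, and let $T$ be the complete $d'$-ary tree of height $h$. Let $N$ be a sufficiently large integer. Independently for each node $t$ of depth $s\ge 1$, choose $n(t)$ uniformly from $\{(h-s)N+1,\ldots,(h-s+1)N\}$. Let $\phi$ map the root to a fixed vertex of $Y_{hN+1}$, and map each other node $t$, with parent $t^-$, to $y_{n(t)}(\phi(t^-))$. This is well-defined, and edges of $T$ map to edges of $G$. The class of $\phi(t)$ meets $Y_{n(t)}$ but not $Y_{n(t)+1}$, so it determines $n(t)$. Hence $\phi$ is injective with probability tending to 1 as $N\to\infty$.

Let $t,t'$ be distinct nodes that are neither adjacent nor siblings, with $t$ at least as deep as $t'$. Then $t^-$ is not the root, and $t'$ is neither $t^-$ nor a descendant of $t^-$. Condition on all choices except $n(t^-)$. This determines $\phi(t')$, while $C(\phi(t^-))$ takes $N$ different values with equal probability. Since $\phi(t)$ marks $C(\phi(t^-))$, (1) implies that $\phi(t)$ is adjacent to $\phi(t')$ with probability at most $c/N$.

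So for some outcome, $\phi$ is injective and the only extra edges join siblings. By keeping $d$ pairwise nonadjacent children at each node, we obtain an $h$-tree, a contradiction. This completes the proof of \ref{undominated}.~\bbox

\section{Fans}

An {\em $(r,m)$-fan} in $X\subseteq U$ is a subgraph of $G[X]$ that is a rooted complete $m$-ary tree of height $r$, such that:
\begin{itemize}
\item the children of each node form a set that is free in $X$; and
\item if two nodes are adjacent in $G$, then one is an ancestor of the other.
\end{itemize}
By \ref{scheme}, we may fix a scheme on some large set $X^*\subseteq U$. We call it the {\em outer} scheme, and linearly order the classes of each of its partitions. Adjacent vertices $u,v\in X^*$ are in different classes of each partition. The {\em sign} of $(u,v)$ is the vector that records, for each partition, which of their two classes comes first. There are finitely many signs. A fan in $X^*$ {\em has sign $\sigma$} if each pair (parent, child) in it has sign $\sigma$. In that case no outer class contains two nodes of the same branch.

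\begin{thm}\label{nofan}
There exist $r,m$ such that, for every $\sigma$, no $(r,m)$-fan in $X^*$ has sign $\sigma$.
\end{thm}
\Proof
Let $c\ge 1$ bound both the sizes of the lists in the outer scheme and the number of vertices of a free subset of $N(v)$ that they miss. Let $r=1+c+\cdots+c^{h-1}$, let $m$ be sufficiently large, and suppose that there is an $(r,m)$-fan with some sign.

Each branch induces a graph on the set of levels $\{0,\ldots,r\}$. By the pigeonhole principle, applied from the leaves upwards, there is an $(r,\max(d,c+1))$-fan in which all branches induce the same graph $\Gamma$. Consecutive levels are adjacent in $\Gamma$.

Let $v$ be a node of level $a$, and follow a branch down from $v$. Whenever we enter a level adjacent to $a$ in $\Gamma$, the available children form a free subset of $N(v)$, so we can choose one that lies in a class from $\lst(v)$. No class occurs twice on the branch. Hence $a$ has at most $c$ later neighbours in $\Gamma$.

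Every level can be reached from $0$ by an increasing path in $\Gamma$, and at most $r$ levels can be reached in fewer than $h$ steps. So some shortest increasing path has at least $h$ edges. It is induced; let $a_0,\ldots,a_h$ be its first vertices. Start from the root of the fan. For each selected node of level $a_i$ with $i<h$, take $d$ of its children, and select one node of level $a_{i+1}$ at or below each of them. The selected nodes induce an $h$-tree, a contradiction.~\bbox

We can now prove \ref{main}, by showing that the graph $G$ of section~2 does not exist.

\medskip
\noindent{\bf Proof of \ref{main}.}\ \
Consider the signs one after another. For a sign $\sigma$, choose $r_\sigma$ maximum such that the current large set has a large subset, all of whose large subsets contain $(r_\sigma,m)$-fans of sign $\sigma$ for every $m$. This is possible by \ref{nofan}, since a single vertex is a fan of height zero. Pass to that subset. By maximality, we may pass to a further large subset that, for some $m$, contains no $(r_\sigma+1,m)$-fan of sign $\sigma$. In this way we obtain a large $X'\subseteq X^*$ and an integer $m_0$ such that:

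\step{1}{For each sign $\sigma$, every large subset of $X'$ contains $(r_\sigma,m)$-fans of sign $\sigma$ for all $m$, but $X'$ contains no $(r_\sigma+1,m_0)$-fan of sign $\sigma$.}

Take a minimal scheme within $X'$, with partitions $P_1,\ldots,P_K$. From now on, classes and lists refer to this scheme, while signs still refer to the outer scheme. Let $C_i(x)$ be the class of $P_i$ containing $x$.

The conclusion of \ref{undominated} passes to subsets. So by applying it $K$ times we obtain a large set $Y$, on which the scheme is defined, that satisfies its conclusion for all of $P_1,\ldots,P_K$. After shrinking $Y$, we may assume that for each $i$ the sign of $(w_{C_i(x)},x)$ is the same for all $x\in Y$. For $C\in P_i$, call this sign $\sigma(C)$.

\step{2}{For each class $C$ there are sets $W(C)\subseteq Y$ and $W'(C)\subseteq U$, of bounded size, with the following property. Let $\sigma=\sigma(C)$, let $\tau$ be a $j$-tree in $Y$, and let $F$ be an $(r_\sigma,m_0)$-fan in $Y$ of sign $\sigma$, such that $\tau$ and $F$ have the same root and it belongs to $C$. Then $W'(C)$ hits $\tau$, or $W(C)$ hits $F$.}

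Apply \ref{pq} to these pairs $(\tau,F)$. One kind of probe is a vertex of $U$, which catches the pair if it hits $\tau$. The other kind is a vertex of $Y$, which catches the pair if it hits $F$. Suppose that for some class $C$ there are sufficiently many pairs of which each probe catches at most $D$. Then $m_0$ of their fans do not hit one another. The roots of these fans form a free set, and are pairwise nonadjacent because $C$ is stable. The vertex $w_C$ is in none of the fans, since they and the pairs $(w_C,\text{root})$ all have sign $\sigma$. So $w_C$ and these fans form an $(r_\sigma+1,m_0)$-fan of sign $\sigma$ in $X'$, contrary to (1). Thus the second outcome of \ref{pq} holds, and so does (2).

\medskip

Make a digraph on the classes, with an edge from $C$ to each class in $\lst(w)$ for each $w\in W(C)$. It has bounded outdegree. Let $\Gamma(C)$ be the set of classes that can be reached from $C$ in at most $K$ steps, including $C$. Let $W^*(C)$ be the union of the sets $W(C')$ with $C'\in\Gamma(C)$. These sets have bounded size. Colour the classes with finitely many colours, so that the colour of $C$ differs from that of every other class in $\Gamma(C)$. By the choice of $Y$, there is a large $Y_0\subseteq Y$ such that for $1\le i\le K$:
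\begin{itemize}
\item all classes of $P_i$ that meet $Y_0$ have the same colour; and
\item no $x\in Y_0$ has a neighbour in $W^*(C_i(x))$.
\end{itemize}
Let $b$ bound the sizes of all the sets $W(C)$ and $W'(C)$. Let $c\ge 1$ bound the sizes of the lists and the number of vertices they miss. Put
$$m_1=(D+1)b+1,\qquad m_2=cm_1+c+1,\qquad m_3=m_0+bm_2.$$
For $0\le s<K$, let $Y_{s+1}$ be the set of vertices that, for every sign $\sigma$, are the root of an $(r_\sigma,m_3)$-fan of sign $\sigma$ in $Y_s$. By (1), $Y_s\setminus Y_{s+1}$ is a finite union of small sets. So each $Y_s$ is large.

\step{3}{Let $0\le s<K$, and let $C$ be a class such that $C\cap Y_{s+1}$ includes an $m_1$-set that is free in $Y$. Then there exist $w\in W(C)$ and $C'\in\lst(w)$ such that $C'\cap Y_s\cap N(w)$ includes an $m_1$-set that is free in $Y$.}

Put $\sigma=\sigma(C)$. At most $Db$ of the $j$-trees witnessing that the given set is free are hit by $W'(C)$. So one of these trees is not hit by $W'(C)$ and has a root $u\notin W(C)$. Take an $(r_\sigma,m_3)$-fan of sign $\sigma$ in $Y_s$ with root $u$.

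Suppose that each $w\in W(C)$ is equal or adjacent to fewer than $m_2$ children of each node. Then, working down from $u$, we can select an $(r_\sigma,m_0)$-fan that is not hit by $W(C)$, contrary to (2). Hence some $w\in W(C)$ is adjacent to at least $m_2-1=cm_1+c$ children of one node. These children form a free subset of $N(w)$, so at least $m_1$ of them lie in one class from $\lst(w)$. So (3) holds.

\medskip

By \ref{generic}, some class $A_0$ includes an $m_1$-set that is free in $Y_K$. Apply (3) $K$ times. We obtain classes $A_0,\ldots,A_K$, all meeting $Y_0$, and for $1\le s\le K$ a vertex $w_s\in W(A_{s-1})$ that has a neighbour in $A_s\cap Y_0$ and satisfies $A_s\in\lst(w_s)$.

Two of these classes, say $A_s$ and $A_{s'}$ with $s<s'$, belong to the same partition, and so have the same colour. Since $A_{s'}\in\Gamma(A_s)$, it follows that $A_{s'}=A_s$. But $A_{s'-1}\in\Gamma(A_s)$, and therefore $w_{s'}\in W^*(A_s)$. So some vertex of $A_s\cap Y_0$ has a neighbour in $W^*(A_s)$, contrary to the choice of $Y_0$. This completes the proof of \ref{main}.~\bbox

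\section{A rooted version is false}

\noindent{\bf Proof of \ref{rooted}.}\ \
Given $m$, let $N$ be sufficiently large. The vertices are the increasing sequences from $\{1,\ldots,N\}$ with length between $2$ and $m+1$. We join $(a_1,\ldots,a_s)$ to each vertex that is an initial segment of $(a_2,\ldots,a_s)$, and call the latter its {\em out-neighbours}. Keeping only the first two entries gives a homomorphism to the shift graph, so there are no triangles.

Take a proper colouring with fewer than $m$ colours. By Ramsey's theorem, there are $m+1$ numbers such that the colour of a sequence drawn from them depends only on its length. But every two of the $m$ lengths occur at the ends of an edge between such sequences, a contradiction. So the chromatic number is at least $m$.

In a non-null induced subgraph, choose a vertex $v$ with smallest first entry. All its neighbours in the subgraph are out-neighbours. Let $u_1,u_2,u_3$ be any three of them, in increasing order of length, so that each is an initial segment of the next. Every out-neighbour of $u_2$ is an out-neighbour of $u_3$. Every vertex that has $u_2$ as an out-neighbour also has $u_1$ as an out-neighbour. Thus each neighbour of $u_2$ is adjacent to $u_1$ or $u_3$, and $v$ is not the centre of an induced one-subdivision of $K_{1,3}$.~\bbox

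\end{document}
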